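\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,url,mathptmx}
\numberwithin{equation}{section}
\newtheorem{Def}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\cox}{\operatorname{cox}}
\newcommand{\ii}{\sqrt{-1}}

\begin{document}
\title[Toda systems with variable coefficients]{Sharp classification of blowup limits for Toda systems with variable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For singular $SU(3)$ Toda systems with coefficients bounded in $C^2$, we prove that the local energy takes exactly six values, whatever the strength of the source. This is false for coefficients bounded in $C^{1,\alpha}$, $\alpha<1$. The six values come from an orbit of the Weyl group, and we determine all Cartan matrices for which the corresponding statement is true. It holds for all sources if and only if the Coxeter number is at most $3$, and it holds in the absence of sources if and only if the Coxeter number is at most $7$. In every other case there are counterexamples whose coefficients tend to $1$ in $C^\infty$.
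\end{abstract}

\maketitle

\section{Introduction}

Toda systems arise in non-abelian Chern--Simons theory and in the geometry of holomorphic curves, see \cite{lwy,yang}. Near a singular source they take the form
\begin{equation}\label{sys}
\Delta u_i^k+\sum_{j\in I}a_{ij}h_j^ke^{u_j^k}=4\pi\gamma_i^k\delta_0\quad\mbox{in }B_1\subset\mathbb R^2,\qquad i\in I=\{1,\dots,n\},
\end{equation}
where $A=(a_{ij})$ is the Cartan matrix of a simple Lie algebra and $k$ indexes a sequence of solutions. The matrix $A_1$ gives the Liouville equation and $A_n$ gives the $SU(n+1)$ Toda system. A priori estimates and degree formulas on surfaces depend on knowing how much energy such a sequence can concentrate at a point.

We work in the setting of Lin--Wei--Zhang \cite{lwz}, with their $C^3$ bound on the coefficients weakened to a $C^2$ bound. The functions $h_i^k$ are smooth and
\begin{equation}\label{ah}
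\frac1C\le h_i^k\le C,\qquad \|h_i^k\|_{C^2(B_1)}\le C,\qquad \gamma_i^k\to\gamma_i>-1.
\end{equation}
The regular parts $u_i^k-2\gamma_i^k\log|x|$ are continuous on $\bar B_1$, and
\begin{equation}\label{au}
\max_Ku_i^k\le C(K)\ \mbox{ for }K\subset\subset B_1\setminus\{0\},\qquad
\mathop{\rm osc}_{\partial B_1}u_i^k\le C,\qquad \int_{B_1}h_i^ke^{u_i^k}\le C.
\end{equation}
Passing to subsequences without further mention, we define the local energy (or local mass) $\sigma$ and the numbers $\mu_i$ by
$$\sigma_i=\lim_{\delta\to0}\lim_{k\to\infty}\frac1{2\pi}\int_{B_\delta}h_i^ke^{u_i^k},\qquad \mu_i=1+\gamma_i .$$

For the regular $SU(3)$ system, Jost--Lin--Wang \cite{jlw} found the possible values of $\sigma$. For the singular system, the main theorem of \cite{lwz} places $\sigma$ in a finite set $\Sigma$, generated from six initial points by repeatedly intersecting an ellipse with horizontal and vertical lines. Lin--Wei--Yang--Zhang \cite{lwyz} showed that each $\sigma_i/2$ is an integer combination of $1,\mu_1,\mu_2$, and that only the six initial points occur when these three numbers are linearly independent over $\mathbb Q$. The recent degree computation of Lee--Li--Wei--Yang--Zhang \cite{llwyz} still has to use $\Sigma$ for general sources. Our first theorem removes all the additional points.

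\begin{thm}\label{su3}
Let $A=A_2$ and let $u^k$ satisfy \eqref{sys}, \eqref{ah} and \eqref{au}. Then $(\sigma_1,\sigma_2)$ is one of
\begin{gather*}
(0,0),\quad(2\mu_1,0),\quad(0,2\mu_2),\quad(2\mu_1,2\mu_1+2\mu_2),\\
(2\mu_1+2\mu_2,2\mu_2),\quad(2\mu_1+2\mu_2,2\mu_1+2\mu_2).
\end{gather*}
\end{thm}

All six values occur, already for $h_i^k\equiv1$ \cite{nie1}. The regularity required in \eqref{ah} is also optimal, in the following sense.

\begin{thm}\label{rough}
Let $A=A_2$ and suppose that $\mu_1+2\mu_2=3N$ for a positive integer $N$. There are solutions of \eqref{sys} and \eqref{au}, with $\gamma^k\equiv\gamma$ and smooth coefficients $h_i^k\to1$ in $W^{2,p}(B_1)$ for every $p<\infty$, such that $(\sigma_1,\sigma_2)=(2N,4N)$. If $\mu_1\ne N$, this is not one of the six values above.
\end{thm}

\begin{rem}
For $\gamma=(3,0)$ the pair $(4,8)$ belongs to $\Sigma$ and satisfies the integrality condition of \cite{lwyz}. By the two theorems it is impossible for coefficients bounded in $C^2$, and it is attained for coefficients bounded in $C^{1,\alpha}$, for any $\alpha<1$.
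\end{rem}

To discuss other Cartan matrices, let $\alpha_1,\dots,\alpha_n$ be simple roots in a Euclidean space $\mathbb E$, with $a_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle$ and $\alpha_i^\vee=2\alpha_i/|\alpha_i|^2$. Let $W$ be the Weyl group and $Q=\sum_i\mathbb Z\alpha_i$. Define $\rho,\mu,\lambda\in\mathbb E$ by
$$\langle\rho,\alpha_i^\vee\rangle=1,\qquad\langle\mu,\alpha_i^\vee\rangle=\mu_i,\qquad\lambda=\mu-\frac12\sum_{j\in I}\sigma_j\alpha_j .$$
In type $A_n$ we take $\mathbb E=\{x\in\mathbb R^{n+1}:\sum_ax^{(a)}=0\}$ and $\alpha_i=e_i-e_{i+1}$, so that $W$ permutes the coordinates $x^{(a)}$.

\begin{Def}
The pair $(A,\gamma)$ has the \emph{Weyl property} if $\lambda\in W\mu$ for every sequence satisfying \eqref{sys}, \eqref{ah} and \eqref{au}.
\end{Def}

Theorem \ref{su3} says that $(A_2,\gamma)$ always has this property. Lin--Yang--Zhong \cite{lyz} proved $\lambda\in W\mu+Q$ in types $A_n,B_n,C_n,G_2$. When $h_i^k\equiv1$, Nie \cite{nie2} recently proved $\lambda\in W\mu$ for all $A$ and $\gamma$, and noted that variable coefficients are not covered by his argument. It is natural to expect the Weyl property to hold in general. We show that it does not, and we find the exact boundary in terms of the Coxeter number $\cox(A)$.

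\begin{thm}\label{main}
Let $A$ be the Cartan matrix of a simple Lie algebra.
\begin{enumerate}
\item $(A,\gamma)$ has the Weyl property for every $\gamma$ if and only if $\cox(A)\le3$, that is, $A=A_1$ or $A_2$.
\item $(A,0)$ has the Weyl property if and only if $\cox(A)\le7$, that is, $A$ is one of $A_1,\dots,A_6$, $B_2$, $B_3$, $C_3$, $D_4$, $G_2$.
\end{enumerate}
In all the remaining cases there are counterexamples with $\gamma^k\equiv\gamma$ and $h_i^k\to1$ in $C^\infty(\bar B_1)$. In (1) the source $\gamma$ can be taken arbitrarily small.
\end{thm}

For instance, the regular $SU(n+1)$ system has the Weyl property up to $SU(7)$, while the regular $SU(8)$ system admits the local energy $(2,4,12,18,12,4,2)$, which comes from no permutation. The positive statements rest on the following constraints.

\begin{thm}\label{constraints}
Under \eqref{sys}, \eqref{ah} and \eqref{au} we have $|\lambda|=|\mu|$ and $\lambda\in W\mu+Q$. If $A=A_n$, then in addition
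\begin{equation}\label{cubic}
\sum_{a=1}^{n+1}(\lambda^{(a)})^3=\sum_{a=1}^{n+1}(\mu^{(a)})^3 .
\end{equation}
\end{thm}

\begin{rem}
The new part of Theorem \ref{constraints} is \eqref{cubic}. The equality $|\lambda|=|\mu|$ is the Pohozaev identity of \cite{lwz}. Our proof of the congruence, valid in all types, uses holonomy, a tool introduced in this problem in \cite{jlw}. The positive part of Theorem \ref{main}(2) was known in rank two \cite{jlw,lwyz}. For $A_3,A_4,B_3,C_3$ it can also be deduced from \cite{lyz} and the Pohozaev identity.
\end{rem}

\begin{rem}
If $\lambda=T\mu+q$ with $T\in W$ and $0\ne q\in Q$, then $|q|\le2|\mu|$ and $2\langle T\mu,q\rangle+|q|^2=0$. So for every $A$ the Weyl property holds when $\gamma$ lies outside a locally finite union of hyperplanes. We do not list all possible local energies in the cases where it fails. The coefficients in our counterexamples depend on $k$, as \eqref{ah} allows, and we do not know whether one fixed set of coefficients would suffice.
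\end{rem}

The ideas of the proofs are as follows. For \eqref{cubic} we compare the cubic $W$-invariant of \cite{lwy} at the source and on a circle enclosing the local energy, as Nie \cite{nie2} does for constant coefficients. With variable coefficients this invariant is not holomorphic. Its $\bar\partial$-derivative contains the singular interaction of neighboring components, which cannot be estimated in absolute value. We bound it by using the equations themselves, moving along the Dynkin diagram one edge at a time. No selection of bubbles is needed.

The counterexamples are built from towers of bubbles placed at several points that collapse to the source. Towers at one point were constructed in \cite{mpw,bp}. With constant coefficients, a bubble of degree $m$ can form only if a condition of order $m$ on the surrounding field is satisfied. For $m\ge3$ we show that this condition can be traded for an arbitrarily small value of $\Delta\log h_i^k$, provided the bubble is not radial. (For the scalar equation, blowup at an integer source with $\Delta\log h\neq0$ is studied in \cite{wu}.) Only conditions of order one and two remain. They resemble the Bethe equations of \cite{mv}, but they have solutions that do not correspond to the Weyl group.

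Section two contains the basic estimates, and section three proves Theorems \ref{constraints} and \ref{su3}. In section four we insert a single bubble into an approximate solution, and in section five we combine bubbles. Theorems \ref{rough} and \ref{main} are proved in section six.

\section{Estimates around the concentration region}

We use the complex variable $z$, so that $\Delta=4\partial\bar\partial$, and usually omit the index $k$. Let
$$f_i=\frac1{4\pi}h_i^ke^{u_i^k},\qquad d\nu_i=f_i\,dx,\qquad\omega_i(z)=\int_{B_1}\frac{d\nu_i(\zeta)}{z-\zeta},\qquad m_i=\frac{\sigma_i}2 .$$
Then $\bar\partial\omega_i=\pi f_i$. Green's representation formula gives
\begin{equation}\label{green}
\log f_i=2\gamma_i^k\log|z|-2\sum_ja_{ij}\int_{B_1}\log|z-\zeta|\,d\nu_j(\zeta)+\log h_i^k+\mathcal H_i,
\end{equation}
where $\mathcal H_i$ is harmonic. By \eqref{au}, the derivatives of $\mathcal H_i$ are bounded on $B_{1/2}$ uniformly in $k$. Hence, away from the origin,
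\begin{equation}\label{first}
\partial f_i=f_i\Big(\frac{\gamma_i^k}z-\sum_ja_{ij}\omega_j+b_i\Big),\qquad\|b_i\|_{C^1(B_{1/2})}\le C.
\end{equation}
By a diagonal argument we choose $r_k\to0$ and $L_k\to\infty$, with $L_kr_k\to0$, such that
\begin{equation}\label{radii}
\nu_i(B_{r_k/L_k})\to m_i,\qquad\nu_i(B_{L_kr_k})\to m_i,\qquad i\in I.
\end{equation}
Throughout, $\chi$ is a smooth radial function equal to $1$ on $B_1$ and compactly supported in $B_2$. We put $\chi_k(z)=\chi(z/r_k)$.

The first lemma adapts the source and outer asymptotics of \cite{nie2} to variable coefficients.

\begin{lem}\label{circle}
Let $l\in\{0,1,2\}$. As $k\to\infty$,
$$|z|^2f_i\to0,\qquad z^{l+1}\partial^l\omega_i\to(-1)^l\,l!\,m_i\qquad\mbox{uniformly for }r_k\le|z|\le2r_k.$$
For fixed $k$, both $|z|^2f_i$ and $z^{l+1}\partial^l\omega_i$ tend to $0$ as $z\to0$.
\end{lem}

\noindent{\bf Proof of Lemma \ref{circle}:}
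Let $\hat f_i(y)=r_k^2f_i(r_ky)$, $\hat\omega_i(y)=r_k\omega_i(r_ky)$ and $\Omega=\{1/4<|y|<4\}$. In the rescaled form of \eqref{green}, the mass outside $\{1/8<|y|<8\}$ contributes a function with bounded gradient on $\Omega$. Therefore
$$\log\hat f_i=c_i+U_i+O(1)\quad\mbox{in }\Omega,$$
where $c_i$ is a constant and, by \eqref{radii}, $U_i$ is the logarithmic potential of a signed measure on $B_8$ of total variation $o(1)$. By the Brezis--Merle inequality \cite{bm}, $e^{|U_i|}$ is bounded in $L^4(\Omega)$. Since $\int_\Omega\hat f_i\to0$, we get $c_i\to-\infty$, and then $\hat f_i\to0$ in $L^4(\Omega)$.

It follows that each $\hat\omega_j$ is bounded in $C^{0,1/2}_{loc}(\Omega)$. By \eqref{first} so is $\nabla\log\hat f_i$, and thus $\hat f_i\to0$ in $C^{1,1/2}_{loc}(\Omega)$. By \eqref{radii}, $\hat\omega_i\to m_i/y$ in $L^1(\Omega)$. Schauder estimates for $\bar\partial\hat\omega_i=\pi\hat f_i$ improve this to convergence in $C^2_{loc}(\Omega)$, which is the first assertion.

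For fixed $k$ the measures $\nu_i$ have no atoms. The same argument then applies to any sequence of radii tending to $0$, with $m_i$ replaced by $0$. $\Box$

\medskip

Let $\varphi$ be a complex Lipschitz function, compactly supported in $B_{1/2}$, with $\varphi(0)=0$. We define
$$I_{ij}(\varphi)=\int\varphi\,\omega_j\,d\nu_i=\iint\frac{\varphi(z)}{z-\zeta}\,d\nu_i(z)\,d\nu_j(\zeta).$$
For fixed $k$ the double integral converges absolutely, because $f_j=O(|z|^{2\gamma_j^k})$ and $\gamma_j^k>-1$.

\begin{lem}\label{inter}
We have
\begin{align}
I_{ij}(\varphi)+I_{ji}(\varphi)&=\iint\frac{\varphi(z)-\varphi(\zeta)}{z-\zeta}\,d\nu_i(z)\,d\nu_j(\zeta),\label{sym}\\
\sum_ja_{ij}I_{ij}(\varphi)&=\int\Big(\partial\varphi+\gamma_i^k\frac\varphi z+b_i\varphi\Big)d\nu_i.\label{test}
\end{align}
If $A=A_n$ and $|i-j|\le1$, then $|I_{ij}(\varphi)|\le C\Lip\varphi$, with $C$ independent of $k$ and $\varphi$.
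\end{lem}

\noindent{\bf Proof of Lemma \ref{inter}:}
Exchanging $z$ and $\zeta$ gives \eqref{sym}. Identity \eqref{test} is \eqref{first} multiplied by $\varphi$ and integrated by parts. There is no boundary term at the origin, since $|z|^2f_i\to0$ there.

Both right hand sides are $O(\Lip\varphi)$. By \eqref{sym}, $I_{ii}=O(\Lip\varphi)$. For $A=A_n$, \eqref{sym} and \eqref{test} then give
$$I_{i,i+1}=-I_{i,i-1}+O(\Lip\varphi)=I_{i-1,i}+O(\Lip\varphi),$$
where terms with index $0$ are absent. The bound follows by induction on $i$. $\Box$

\section{Pohozaev identities of order two and three}

\noindent{\bf Proof of Theorem \ref{constraints}:}
Let $\mu^k$ be defined like $\mu$, with $\gamma^k$ in place of $\gamma$.

\medskip

{\bf Step one: $|\lambda|=|\mu|$.}
Take $\varphi=z\chi_k$, whose Lipschitz constant is bounded. The kernel in \eqref{sym} is then bounded. It equals $1$ if both points lie in $B_{r_k}$, and it is $O(1/L_k)$ if one of them lies outside $B_{L_kr_k}$. By \eqref{radii}, the right hand side of \eqref{sym} tends to $m_im_j$, and that of \eqref{test} tends to $\mu_im_i$. Multiplying \eqref{test} by $|\alpha_i|^2/2$ and summing over $i$, we obtain
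$$\frac12\sum_{i,j}\langle\alpha_i,\alpha_j\rangle m_im_j=\sum_im_i\langle\mu,\alpha_i\rangle .$$
This is $|\lambda|^2=|\mu|^2$.

\medskip

{\bf Step two: $\lambda\in W\mu+Q$.}
Consider the complex simple Lie algebra with Chevalley generators $E_i,F_i,H_i$ and $[H_j,E_i]=a_{ij}E_i$. Identifying $H_j$ with $\alpha_j$, we identify its real Cartan subalgebra with $\mathbb E$ and its coroot lattice with $Q$. Let $G$ be the corresponding simply connected compact group. For $x,x'\in\mathbb E$, the elements $\exp(2\pi\ii\,x)$ and $\exp(2\pi\ii\,x')$ are conjugate in $G$ if and only if $x'\in Wx+Q$ (see \cite[Chapters IV, V]{btd}).

Define the $\mathbb E$-valued function $\mathcal V$ by $\langle\mathcal V,\alpha_i^\vee\rangle=\log f_i$, and put
$$\mathcal A=\Big(\frac12\partial\mathcal V+\sum_i\sqrt{\pi f_i}\,E_i\Big)dz-\Big(\frac12\bar\partial\mathcal V+\sum_i\sqrt{\pi f_i}\,F_i\Big)d\bar z.$$
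This is a $G$-connection on $B_1\setminus\{0\}$. In its curvature the $E_i$ and $F_i$ components cancel, which leaves
$$-\Big(\frac14\Delta\mathcal V+\pi\sum_jf_jH_j\Big)dz\wedge d\bar z.$$
By \eqref{sys}, the pairing of the bracket with $\alpha_i^\vee$ is $\frac14\Delta\log h_i^k$. So the curvature is bounded uniformly in $k$. Using a radial gauge, we see that the holonomies along $|z|=r_k$ and $|z|=s<r_k$ are conjugate up to an error $O(r_k^2)$.

The angular component of $\mathcal A$ is $\ii\re(z\partial\mathcal V)+O(\sum_i|z|\sqrt{f_i})$. By \eqref{first} and Lemma \ref{circle}, it tends to $\ii(\mu^k-\rho)$ as $z\to0$, and it equals $\ii(\lambda-\rho)+o(1)$ on $|z|=r_k$. Letting $s\to0$ and then $k\to\infty$, and using the compactness of $G$, we get $\lambda-\rho\in W(\mu-\rho)+Q$. The claim follows because $W\rho\subset\rho+Q$.

\medskip

{\bf Step three: the cubic identity.}
Let $A=A_n$ with $n\ge2$, the case $n=1$ being trivial. Put
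$$X=(X_1,\dots,X_{n+1})=\frac{\mu^k-\rho}z-\sum_j\omega_j\alpha_j,$$
and define $\mathcal W_2,\mathcal W_3$ by
$$\mathcal L=(\partial+X_{n+1})\cdots(\partial+X_1)=\partial^{n+1}+\mathcal W_2\partial^{n-1}+\mathcal W_3\partial^{n-2}+\cdots .$$
The function $\mathcal W_3$ is a universal polynomial in the $\partial^lX_a$, $l\le2$. It is homogeneous of weight $3$ when $\partial^lX_a$ is given weight $l+1$.

First consider the model $X=(x-\rho)/z$ with $x\in\mathbb E$. The coefficient of $\partial^{n+1-j}$ in $\mathcal L$ is then of the form $P_j(x)z^{-j}$. Applying $\mathcal L$ to $z^s$ gives
$$\prod_{a=1}^{n+1}\Big(s-\frac n2+x^{(a)}\Big)=\sum_{j=0}^{n+1}P_j(x)\prod_{l=0}^{n-j}(s-l).$$
Comparing the coefficients of $s^{n-1}$ and $s^{n-2}$, and using $\sum_ax^{(a)}=0$, we find
\begin{equation}\label{P3}
P_3(x)=\frac13\sum_a(x^{(a)})^3+C_n|x|^2+C_n'
\end{equation}
with constants depending only on $n$.

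Now return to the actual $X$. By Lemma \ref{circle}, $z^3\mathcal W_3\to P_3(\mu^k)$ as $z\to0$, and $z^3\mathcal W_3=P_3(\lambda)+o(1)$ on the support of $\nabla\chi_k$. Stokes' formula therefore yields
\begin{equation}\label{stokes}
\lim_{s\to0}\int_{|z|>s}\chi_kz^2\,\bar\partial\mathcal W_3=\pi\big(P_3(\lambda)-P_3(\mu^k)\big)+o(1).
\end{equation}

To compute $\bar\partial\mathcal W_3$, note that $\bar\partial X=-\pi\sum_if_i\alpha_i$, and that \eqref{first} is the operator identity
$$f_i\circ(\partial+X_i)-(\partial+X_{i+1})\circ f_i=-b_if_i .$$
Consequently
$$[\bar\partial,\mathcal L]=-\pi\sum_{i=1}^n(\partial+X_{n+1})\cdots(\partial+X_{i+2})\circ b_if_i\circ(\partial+X_{i-1})\cdots(\partial+X_1).$$
Taking the coefficient of $\partial^{n-2}$ and using $\sum_aX_a=0$, we get
$$\bar\partial\mathcal W_3=-\pi\sum_{i=1}^n\Big((n-i)\,\partial(b_if_i)-(X_i+X_{i+1})\,b_if_i\Big).$$
Here $X_i+X_{i+1}=d_i^k/z+\omega_{i-1}-\omega_{i+1}$, where the $d_i^k$ are bounded constants and $\omega_0=\omega_{n+1}=0$.

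We insert this into \eqref{stokes}. The terms with $\partial(b_if_i)$ are $O(r_k)$ after an integration by parts, and the terms with $d_i^k$ are $O(r_k)$ directly. The remaining terms are multiples of $I_{i,i\pm1}(\chi_kz^2b_i)$. Since $b_i$ is bounded in $C^1$, we have $\Lip(\chi_kz^2b_i)=O(r_k)$, so these terms are $O(r_k)$ by Lemma \ref{inter}. Hence $P_3(\lambda)=P_3(\mu)$. Together with \eqref{P3} and Step one, this gives \eqref{cubic}. $\Box$

\medskip

\noindent{\bf Proof of Theorem \ref{su3}:}
By Theorem \ref{constraints}, the vectors $\lambda,\mu\in\mathbb R^3$ have the same first three power sums. So $\lambda$ is a permutation of $\mu$. We have
$$\sigma_1=2(\mu^{(1)}-\lambda^{(1)}),\qquad\sigma_2=2(\lambda^{(3)}-\mu^{(3)}),\qquad\mu^{(i)}-\mu^{(i+1)}=\mu_i,$$
and the six permutations give the six pairs in the statement. $\Box$

\section{Insertion of one bubble}

In this section and the next we construct solutions, and the notation of section two is no longer in force. We work with the functions $v_l=\log(h_le^{u_l}/4)$ and recover the coefficients at the end. For $J\subset I$ we define the \emph{defect} of $v=(v_1,\dots,v_n)$ by
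$$\kappa_l^J[v]=\Delta v_l+4\sum_{j\in J}a_{lj}e^{v_j},\qquad l\in I.$$
It is computed away from the logarithmic poles of $v$, and extended across them when it is smooth. The components in $J$ are those that already have a density. The others are still represented by point masses. A function is called \emph{even} if it is invariant under complex conjugation of the variable.

Fix an integer $m\ge1$ and let $s=\min\{m,2\}$. Put
$$V(y)=\frac{m^2|y|^{2m-2}}{(1+|y^m-1|^2)^2},\qquad L=\Delta+8V,\qquad
q(y)=\begin{cases}\re y,&m=1,\\ |y|^2,&m\ge2.\end{cases}$$
Thus $q$ is even and homogeneous of degree $s$. By the nondegeneracy theorem of del Pino--Esposito--Musso \cite{dem}, the bounded solutions of $LZ=0$ in $\mathbb C$ are spanned by
$$Z_0=\frac{1-|y^m-1|^2}{1+|y^m-1|^2},\qquad Z_1=\frac{\re(y^m-1)}{1+|y^m-1|^2},\qquad Z_2=\frac{\operatorname{Im}(y^m-1)}{1+|y^m-1|^2}.$$
Let $\|F\|_*=\sup(1+|y|)^{5/2}|F(y)|$. We note that $\|(1+|y|)^{s+1/2}V\|_*<\infty$.

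\begin{lem}\label{linear}
There is a linear map which assigns to each even $F$ with $\|F\|_*<\infty$ an even function $\phi$ and a real number $\tau$ such that
$$L\phi+4\tau Vq=F\ \mbox{ in }\mathbb C,\qquad\frac{|\phi(y)|}{\log(2+|y|)}+|\nabla\phi(y)|+|\tau|\le C\|F\|_* .$$
\end{lem}

\noindent{\bf Proof of Lemma \ref{linear}:}
Let $\ell=\log(1+|y|^2)$. Then $\|L\ell\|_*<\infty$, and Green's formula gives $\int Z_0L\ell=-4\pi$ and $\int Z_1L\ell=0$. The substitution $\zeta=y^m-1$ gives
$$\int VqZ_1=m\int_{\mathbb C}\frac{\tilde q(\zeta)\re\zeta}{(1+|\zeta|^2)^3},$$
where $\tilde q=1+\re\zeta$ if $m=1$ and $\tilde q=|1+\zeta|^{2/m}$ if $m\ge2$. This integral is positive, because $\tilde q(\zeta)>\tilde q(-\bar\zeta)$ whenever $\re\zeta>0$. Hence there are unique numbers $\tau,d=O(\|F\|_*)$ for which $F_0=F-4\tau Vq-dL\ell$ is orthogonal to $Z_0$ and $Z_1$. Being even, $F_0$ is also orthogonal to $Z_2$.

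Under stereographic projection, $L\phi_0=F_0$ becomes
$$\Delta_{S^2}\phi_0+2(1+|y|^2)^2V\phi_0=\tfrac14(1+|y|^2)^2F_0 .$$
The potential is bounded, and the right hand side has $L^{5/4}(S^2)$ norm $O(\|F\|_*)$. By the Fredholm alternative there is a unique solution $\phi_0\in W^{2,5/4}(S^2)$ orthogonal to the kernel. It is even and $|\phi_0|\le C\|F\|_*$. Interior estimates on unit disks give $|\nabla\phi_0|\le C\|F\|_*$. Take $\phi=\phi_0+d\ell$. $\Box$

\medskip

The next proposition replaces a point mass of the $i$-th component by a bubble. However large $m$ is, only derivatives of order at most two are required to vanish.

\begin{prop}\label{insert}
Let $D$ be a disk centered at $0$ in the $w$-plane, $J\subset I$ and $i\in I\setminus J$. For $l\in I$ let $v_l=2g_l\log|w|+\Phi_l$, where $g_l\in\mathbb Z$ and $\Phi_l$ is smooth and even in $D$. Suppose that
$$g_i=-m-1,\qquad g_j+ma_{ji}\ge0\ \ (j\in J),\qquad\Phi_i(w)-\Phi_i(0)=O(|w|^{s+1}).$$
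Then for all sufficiently negative $c$ there are functions
$$v_l^c=2(g_l+ma_{li})\log|w|+\Phi_l^c,\qquad l\in I,$$
with $\Phi_l^c$ smooth and even, such that:
\begin{enumerate}
\item $v_l^c=v_l+\delta_{li}c$ outside a fixed compact subset of $D$.
\item $\kappa^{J\cup\{i\}}[v^c]\to\kappa^J[v]$ in $C^\infty_{loc}(D)$ as $c\to-\infty$.
\item Let $l\notin J\cup\{i\}$ and $d\in\{1,2\}$. If $d<m$ or $a_{li}=0$, then $\Phi_l^c$ and $\Phi_l$ have the same derivatives of order $d$ at $0$.
\end{enumerate}
\end{prop}

\noindent{\bf Proof of Proposition \ref{insert}:}
We work in a small disk $B_r\subset\subset D$, $r<1$, to be fixed below. The constants $C$ in the first two steps do not depend on $r$ or $c$.

\medskip

{\bf Step one: the equations.}
Define $\epsilon>0$ by $m^2\epsilon^{2m}=e^{c+\Phi_i(0)}$, and let
$$y=w/\epsilon,\qquad P_\epsilon(w)=\epsilon^{2m}+|w^m-\epsilon^m|^2.$$
The unknowns are a function $\phi(y)$ on $B_{r/\epsilon}$, a number $\tau$, and functions $\xi_j(w)$, $j\in J$, on $B_r$. Set
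\begin{gather*}
\psi=\log\frac{|w|^{2m}}{P_\epsilon}+\phi(w/\epsilon),\qquad\eta_l=\sum_{j\in J}a_{lj}\xi_j,\\
\tilde v_l=v_l+a_{li}\psi+\eta_l+\delta_{li}\big(c+\tau q(w/\epsilon)\big).
\end{gather*}
Using $g_i=-m-1$ we find
\begin{align}
e^{\tilde v_i}&=\epsilon^{-2}V(y)e^{2\phi+\tau q+E},\qquad E(y)=\Phi_i(\epsilon y)-\Phi_i(0)+\eta_i(\epsilon y),\nonumber\\
e^{\tilde v_j}&=|w|^{2(g_j+ma_{ji})}P_\epsilon^{|a_{ji}|}e^{\Phi_j+a_{ji}\phi(w/\epsilon)+\eta_j},\qquad j\in J.\label{dens}
\end{align}
We shall solve
\begin{align}
L\phi+4\tau Vq&=-4V\mathcal N,\qquad\mathcal N=e^{2\phi+\tau q+E}-1-2\phi-\tau q,\label{eqphi}\\
-\Delta\xi_j&=4(e^{\tilde v_j}-e^{v_j}),\qquad j\in J.\label{eqxi}
\end{align}
Since $\Delta\log P_\epsilon=4\epsilon^{-2}V(y)$, equation \eqref{eqphi} says that $-\Delta\psi=4e^{\tilde v_i}$ for $w\ne0$. So a solution satisfies
\begin{equation}\label{newdefect}
\kappa_l^{J\cup\{i\}}[\tilde v]=\kappa_l^J[v]+\delta_{li}\,\tau\epsilon^{-s}\Delta q\qquad\mbox{in }B_r,
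\end{equation}
where $\Delta q$ is a constant.

\medskip

{\bf Step two: a fixed point.}
Let $\mathcal K$ be the closed convex set of triples $(\phi,\tau,\xi)\in C^1(\bar B_{r/\epsilon})\times\mathbb R\times C^2(\bar B_r)^J$, with $\phi$ and $\xi$ even, such that
\begin{gather*}
\frac{|\phi(y)|}{\log(2+|y|)}+|\nabla\phi(y)|+|\tau|\le\epsilon^{s+1/4},\\
\xi(0)=0,\qquad\nabla\xi(0)=0,\qquad\|\nabla^2\xi\|_\infty\le\epsilon^{s-1}.
\end{gather*}
Given such a triple, we define $(\phi',\tau')$ by applying Lemma \ref{linear} to $-4V\mathcal N$, extended by zero outside $B_{r/\epsilon}$. We define $\xi_j'$ by solving the Dirichlet problem in $B_r$ with the right hand side of \eqref{eqxi} and zero boundary values, and then subtracting the first order Taylor polynomial at $0$.

On $B_{r/\epsilon}$ the quantity $\epsilon(1+|y|)$ is at most $2$. The functions $\phi$, $\tau q$ and $E$ are bounded there, and each of $|E|$, $\phi^2$ and $(\tau q)^2$ is at most $C(\epsilon(1+|y|))^{s+1}$. Hence
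$$|\mathcal N|\le C\big(|E|+\phi^2+(\tau q)^2\big)\le C\epsilon^{s+1/2}(1+|y|)^{s+1/2}.$$
Thus $\|V\mathcal N\|_*\le C\epsilon^{s+1/2}$, and $(\phi',\tau')$ satisfies the required bound when $\epsilon$ is small.

Next, as functions of $w$, both $P_\epsilon-|w|^{2m}$ and $\phi(w/\epsilon)$ have $C^1(B_r)$ norm at most $C\epsilon^{s-3/4}$. Also $\|\eta_j\|_{C^1(B_r)}\le Cr\|\nabla^2\xi\|_\infty$. By \eqref{dens} and the Schauder estimate, rescaled from the unit disk,
\begin{equation}\label{xiest}
\|\nabla^2\xi'\|_\infty\le C\sum_{j\in J}\|e^{\tilde v_j}-e^{v_j}\|_{C^1(B_r)}\le C\epsilon^{s-3/4}+Cr\|\nabla^2\xi\|_\infty .
\end{equation}
We fix $r$ so that $Cr\le1/2$. For small $\epsilon$ our map then sends $\mathcal K$ into itself. For fixed $\epsilon$ it is continuous and, by elliptic estimates, compact. Schauder's fixed point theorem gives a solution of \eqref{eqphi} and \eqref{eqxi}. It is smooth in the interior, and \eqref{xiest} shows that $\|\xi\|_{C^2}=O(\epsilon^{s-3/4})$.

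\medskip

{\bf Step three: cutting off.}
Let $\Psi_l=\tilde v_l-v_l-\delta_{li}c$. As $c\to-\infty$ we have $\tau\epsilon^{-s}=O(\epsilon^{1/4})$, and $\Psi_l\to0$ locally uniformly in $B_r\setminus\{0\}$. There
$$\Delta\Psi_l=-4a_{li}e^{c+v_i+\Psi_i}-4\sum_{j\in J}a_{lj}e^{v_j}(e^{\Psi_j}-1)+\delta_{li}\tau\epsilon^{-s}\Delta q,$$
so $\Psi_l\to0$ in $C^\infty_{loc}(B_r\setminus\{0\})$. Put
$$v_l^c=v_l+\delta_{li}c+\chi(2w/r)\Psi_l .$$
Property (1) is clear. Property (2) follows from \eqref{newdefect} in $B_{r/2}$, and from the convergence of $\Psi_l$ and $e^c\to0$ elsewhere.

For $l\ne i$ we have, near $0$,
$$\Phi_l^c-\Phi_l=a_{li}\big(\phi(w/\epsilon)-\log P_\epsilon\big)+\eta_l .$$
Here $\eta_l\to0$ in $C^2$, the derivatives of $\log P_\epsilon$ of orders $1,\dots,m-1$ vanish at $0$, and the gradient of $\phi(w/\epsilon)$ is $O(\epsilon^{1/4})$. If $m\ge3$, then $s=2$, and $\phi$, $\tau q$, $E$ are $O(\epsilon^{9/4})$ in $C^1(\{|y|\le1\})$. Schauder estimates for \eqref{eqphi} give $\nabla^2\phi(0)=O(\epsilon^{9/4})$, so the Hessian of $\phi(w/\epsilon)$ at $0$ is $O(\epsilon^{1/4})$.

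Thus the derivatives listed in (3) agree up to $o(1)$. We make them agree exactly by subtracting from $v_l^c$ the product of $\chi(2w/r)$ and an even polynomial of degree at most two with coefficients $o(1)$. Since $l\notin J\cup\{i\}$, this changes the defect only by the Laplacian of that product, and (1) and (2) remain true. $\Box$

\section{Combination of bubbles}

Fix $\gamma$. A \emph{configuration} consists of a total order $\prec$ on $I$, a finite set $S\subset\mathbb C$, and vectors $m(p)\in\mathbb Z_{\ge0}^n$ for $p\in S$. We require $0\notin S$ unless $\gamma=0$. We write
$$g(p)=-Am(p),\qquad M=\sum_{p\in S}m(p),\qquad v_l^0=2\gamma_l\log|z|+2\sum_{p\in S}g_l(p)\log|z-p|.$$
In a holomorphic coordinate $w$ we represent $v_l$ by $v_l+\log|dz/dw|^2$. With this rule the defect is multiplied by $|dz/dw|^2$.

\begin{Def}\label{bal}
A configuration is \emph{balanced} if the following conditions hold at every $p\in S$.
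\begin{enumerate}
\item[(B1)] If $m_i(p)>0$, then $m_i(p)=1+\sum_{l\succ i}|a_{il}|\,m_l(p)$.
\item[(B2)] There is a holomorphic coordinate $w$ centered at $p$ in which each $v_l^0$ is represented by $2g_l(p)\log|w|+\Phi_l$ with $\Phi_l$ even, and
$$\Phi_i(w)-\Phi_i(0)=O\big(|w|^{1+\min\{m_i(p),2\}}\big)\qquad\mbox{whenever }m_i(p)>0.$$
\end{enumerate}
It is \emph{weakly balanced} if, for the indices with $m_i(p)=2$, we only require $O(|w|^2)$ in (B2).
\end{Def}

\begin{prop}\label{realize}
For a balanced configuration there are solutions of \eqref{sys} and \eqref{au} with $\gamma^k\equiv\gamma$, $h_i^k\to1$ in $C^\infty(\bar B_1)$ and $\sigma=2M$. For a weakly balanced configuration the same is true with smooth $h_i^k\to1$ in $W^{2,p}(B_1)$ for every $p<\infty$.
\end{prop}

\noindent{\bf Proof of Proposition \ref{realize}:}
Suppose first that the configuration is balanced. Choose disjoint disks $D_p$ in the coordinates of (B2), all contained in some $B_{R_0/2}$. If $0\notin S$, we choose them disjoint from a disk $B_{4\delta}$. Fix $R>R_0$. Let $\Omega=\bar B_R$ if $0\in S$, and $\Omega=\bar B_R\setminus B_\delta$ otherwise.

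\medskip

{\bf Step one: inserting the components one at a time.}
For each initial segment $J$ of $(I,\prec)$ we construct $v$ with the following properties.
\begin{enumerate}
\item[(a)] Outside a compact subset of $\bigcup_pD_p$ we have $v_l=v_l^0+c_l$, where the $c_l$ are constants and $c_l=0$ for $l\notin J$.
\item[(b)] In $D_p$, $v_l$ is represented by $2g_l^J\log|w|+\Phi_l$, where $g_l^J=-\sum_{j\notin J}a_{lj}m_j(p)$ and $\Phi_l$ is smooth and even. For indices outside $J$ the estimate in (B2) holds.
\end{enumerate}
Since $g_j^J$ is a nonnegative integer for $j\in J$, the defect $\kappa^J[v]$ is smooth on $\Omega$. For $J=\emptyset$ we take $v=v^0$, whose defect is zero.

Let $i$ be the first index outside $J$, and let $c_i$ be very negative. In each $D_p$ with $m=m_i(p)>0$ we apply Proposition \ref{insert} with $c=c_i$. Its hypotheses hold, because $g_i^J=-m-1$ by (B1), and $g_j^J+ma_{ji}=g_j^{J\cup\{i\}}\ge0$ for $j\in J$. Everywhere else we simply add $c_i$ to $v_i$. There $e^{v_i}$ is smooth, since $g_i^J$ is a nonnegative integer when $m_i(p)=0$.

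The new functions satisfy (a) and (b) for $J\cup\{i\}$. Indeed, let $l\succ i$ and $m_l(p)>0$. If $m_i(p)=0$, then $\Phi_l$ is unchanged. Otherwise either $a_{li}=0$, or $m_l(p)<m_i(p)$ by (B1). In both cases part (3) of Proposition \ref{insert} preserves the estimate on $\Phi_l$. Moreover, the new defect converges to the old one in $C^\infty(\Omega)$ as $c_i\to-\infty$.

Choosing the constants successively, we reach $J=I$ with all $c_l$ as negative as we wish, and with $\kappa=\kappa^I[v]$ as small as we wish in any prescribed $C^d(\Omega)$ norm.

\medskip

{\bf Step two: the source.}
Suppose $0\notin S$. In $B_{4\delta}$ we have $e^{v_j}=e^{c_j}e^{v_j^0}$, and $e^{v_j^0}\in L^p(B_{4\delta})$ for some $p>1$. When $\max_lc_l$ is very negative, the contraction principle in $C(\bar B_{4\delta})$ solves
$$-\Delta\xi_j=4\exp\Big(v_j+\sum_{l}a_{jl}\xi_l\Big)\ \mbox{ in }B_{4\delta},\qquad\xi_j=0\ \mbox{ on }\partial B_{4\delta},\qquad j\in I.$$
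As $\max_lc_l\to-\infty$, we have $\xi\to0$ uniformly and in $C^\infty_{loc}(B_{4\delta}\setminus\{0\})$. We replace $v_l$ by $v_l+\chi(z/2\delta)\sum_ja_{lj}\xi_j$. The defect then vanishes in $B_{2\delta}$ and remains small elsewhere.

Whether or not $0\in S$, we now have
\begin{equation}\label{almost}
\Delta v_l+4\sum_{j\in I}a_{lj}e^{v_j}=4\pi\gamma_l\delta_0+\kappa_l\quad\mbox{in }B_R,
\end{equation}
with $\kappa$ smooth and arbitrarily small in any prescribed $C^d(\bar B_R)$ norm. Also $v_l=v_l^0+c_l$ for $|z|\ge R_0$.

\medskip

{\bf Step three: scaling.}
Take $R=k$. Define $h_l^k$ and $u_l^k$ by
\begin{gather*}
\Delta\log h_l^k=k^2\kappa_l(kx)\ \mbox{ in }B_1,\qquad h_l^k=1\ \mbox{ on }\partial B_1,\\
u_l^k(x)=v_l(kx)+\log(4k^2)-\log h_l^k(x).
\end{gather*}
By \eqref{almost}, $u^k$ solves \eqref{sys}. For each $k$ we take $\kappa$ so small and the $c_l$ so negative that
$$\|h_l^k-1\|_{C^k(\bar B_1)}\le\frac1k,\qquad\int_{B_k}|\kappa_l|\le\frac1k,\qquad u_l^k\le-k\ \mbox{ for }\frac{R_0}k\le|x|\le1.$$
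The oscillation of $u_l^k$ on $\partial B_1$ equals that of $v_l^0$ on $\partial B_k$, which is bounded. The flux of $\nabla v_l^0$ through $\partial B_k$ is $4\pi(\gamma_l-(AM)_l)$. Integrating \eqref{almost} and using the invertibility of $A$, we obtain
$$\frac1{2\pi}\int_{B_1}h_j^ke^{u_j^k}=\frac2\pi\int_{B_k}e^{v_j}=2M_j+o(1).$$
Up to $o(1)$, all this energy lies in $B_{R_0/k}$. So \eqref{au} holds and $\sigma=2M$.

\medskip

Finally let the configuration be weakly balanced. If $m_i(p)=2$, the even harmonic function $\Phi_i$ equals $\Phi_i(0)+\theta\re w^2+O(|w|^3)$ for some real $\theta$. Before Step one we subtract $\theta\chi(w/\delta')\re w^2$ from $v_i^0$, which restores (B2). The initial defect is now bounded independently of $\delta'$ and supported in a set of area $O(\delta'^2)$. Choosing $\delta'$ first, for each $k$, we can arrange that $k^2\kappa(k\,\cdot)$ has norm at most $1/k$ in $L^k(B_1)$. Then $h_l^k\to1$ in $W^{2,p}(B_1)$ for all $p<\infty$, and the rest of the proof is unchanged. $\Box$

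\medskip

We shall use configurations with a rotational symmetry. Let $N\ge1$ and let $\mathcal T$ be a finite set of nonzero real numbers. Suppose that $S$ consists of the rings $\{p:p^N=t\}$, $t\in\mathcal T$, and possibly the origin, and that $m(p)$ depends only on $t=p^N$. We write $m[t]$ and $g[t]$ for the common values, with $m[0]=g[0]=0$ if $0\notin S$. For $t\in\mathcal T$ put
\begin{equation}\label{beta}
\beta_l[t]=\mu_l+g_l[0]+\frac N2g_l[t]+N\sum_{t'\in\mathcal T\setminus\{t\}}g_l[t']\frac t{t-t'}.
\end{equation}

\begin{lem}\label{ring}
For such a configuration the following statements hold.
\begin{enumerate}
\item If $0\in S$ and $N\ge3$, then (B2) holds at $0$.
\item Suppose that the nonzero entries of $m[t]$ equal $1$ and sit at pairwise nonadjacent nodes $i$ of the Dynkin diagram. If $\beta_i[t]=0$ at these nodes, then (B2) holds on the ring $p^N=t$.
\item Suppose that $m[t]$ has the entry $m\ge2$ at a node $o$, the entry $1$ on a set $I_0$ of neighbors of $o$, and zeros elsewhere. Suppose also that $a_{io}=-1$ for $i\in I_0$, that $\sum_{i\in I_0}|a_{oi}|=m-1$, and that
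\begin{equation}\label{force}
(m-1)\beta_i[t]+m\beta_o[t]=0,\qquad i\in I_0.
\end{equation}
Then (B2) holds on the ring if $m\ge3$, and its weak form holds if $m=2$.
\end{enumerate}
\end{lem}

\noindent{\bf Proof of Lemma \ref{ring}:}
We have $e^{v_l^0}|dz|^2=|\Theta_l|^2$, where
$$\Theta_l=z^{\mu_l+g_l[0]}\prod_{t\in\mathcal T}(z^N-t)^{g_l[t]}\,\frac{dz}z .$$
At the origin take $w=z$. Then $\Phi_l$ is an even harmonic function of $z^N$, which proves (1).

Near a point $p$ with $p^N=t$, write $z=pe^x$. Then
$$\Theta_l={\rm const}\cdot x^{g_l[t]}\exp\big(\beta_l[t]x+O(x^2)\big)dx,$$
and the power series in the exponent has real coefficients. Substitute $x=w+bw^2+b'w^3$ with $b,b'$ real. Then $\Phi_l-\Phi_l(0)$ is twice the real part of a real power series in $w$, so it is even. The linear coefficient of this series is
$$\beta_l[t]+(g_l[t]+2)b,$$
and its quadratic coefficient is $(g_l[t]+3)b'$ plus terms independent of $b'$.

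For (2) take $b=b'=0$. In (3) we have $g_o[t]=-m-1$ and $g_i[t]=m-2$ for $i\in I_0$. The choice $b=\beta_o[t]/(m-1)$ removes the linear term of $\Phi_o$, and by \eqref{force} it also removes those of the $\Phi_i$. If $m\ge3$, then $g_o[t]+3\ne0$, and we use $b'$ to remove the quadratic term of $\Phi_o$. $\Box$

\section{Proof of Theorem \ref{rough} and Theorem \ref{main}}

Consider first a single ring $\mathcal T=\{1\}$, with $0\notin S$ and with $m[1]$ as in Lemma \ref{ring}(3). Condition (B1) holds for any order beginning with $o$. By \eqref{beta},
$$\beta_o[1]=\mu_o-\frac N2(m+1),\qquad\beta_i[1]=\mu_i+\frac N2(m-2),$$
so \eqref{force} becomes
\begin{equation}\label{onering}
(m-1)\mu_i+m\mu_o=(2m-1)N,\qquad i\in I_0.
\end{equation}

\noindent{\bf Proof of Theorem \ref{rough}:}
Take $o=2$, $I_0=\{1\}$ and $m=2$. Then \eqref{onering} is the hypothesis $\mu_1+2\mu_2=3N$. The configuration is weakly balanced with $M=(N,2N)$, and Proposition \ref{realize} gives the solutions. The only pair in Theorem \ref{su3} with $0<\sigma_1<\sigma_2$ has $\sigma_1=2\mu_1$, which proves the last assertion. $\Box$

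\medskip

\noindent{\bf Proof of Theorem \ref{main}(1):}
For $A_1$ the Weyl property is the identity $|\lambda|=|\mu|$, and for $A_2$ it is Theorem \ref{su3}.

Every other Dynkin diagram contains $A_3$, $B_2$ or $G_2$. In $A_3$ let $o$ be the middle node, $I_0$ the two end nodes, and $m=3$. In $B_2$ or $G_2$ let $o$ be the short root, $I_0$ the long root, and $m=3$ or $4$ respectively. For a small number $\theta\ne0$ put
$$\gamma_i=m\theta\ \ (i\in I_0),\qquad\gamma_o=-(m-1)\theta,\qquad\gamma_l=0\ \mbox{ otherwise}.$$
Then \eqref{onering} holds with $N=1$. Proposition \ref{realize} gives a sequence with $h_l^k\to1$ in $C^\infty$ and
$$\lambda=\mu-m\alpha_o-\sum_{i\in I_0}\alpha_i .$$

Let $s_l$ be the simple reflections and $T_0=s_o\prod_{i\in I_0}s_i$. For $\theta=0$ the right hand side above equals $T_0\rho$. The group $W$ is finite and acts freely on $W\rho$. Hence, for small $\theta$, the relation $\lambda=T\mu$ with $T\in W$ forces $T=T_0$. But for $i\in I_0$ the coefficient of $\alpha_i$ in $\mu-T_0\mu$ is $\mu_i\ne1$. Therefore $\lambda\notin W\mu$. $\Box$

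\medskip

\noindent{\bf Proof of Theorem \ref{main}(2):}
Now $\mu=\rho$. We use the standard models of the root systems \cite{bou}.

\medskip

{\bf Case one: $\cox(A)\le7$.}
By Theorem \ref{constraints}, $\lambda\in\rho+Q$ and $|\lambda|=|\rho|$.

For $B_2$ and $B_3$, the coordinates of $2\lambda$ are odd integers whose squares add up to $10$ and $35$. The only possibilities are $9+1$ and $25+9+1$. For $C_3$ and $D_4$, the coordinates of $\lambda$ are integers whose squares add up to $14$. The only possibilities are $9+4+1$ and $9+4+1+0$. In each case $\lambda$ is a signed permutation of $\rho$, and so lies in $W\rho$. (For $D_4$ the zero coordinate takes care of the parity of the signs.) For $G_2$, $\rho+Q=Q$ is the hexagonal lattice with minimal norm $1$, and $|\rho|^2=7$. This lattice has twelve vectors of squared length $7$, and they form $W\rho$.

Let $A=A_n$ with $n\le6$. Add $\frac n2-3$ to all coordinates of $\lambda$ and $\rho$, and append the integers $n-2,\dots,3$ to both lists (none if $n=6$). The list for $\rho$ becomes $-3,\dots,3$. By Theorem \ref{constraints}, the list for $\lambda$ consists of seven integers $x_a$ with
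$$\sum x_a=0,\qquad\sum x_a^2=28,\qquad\sum x_a^3=0.$$
The odd function $\vartheta(x)=(x^3-x)/6$ takes the values $0,1,4,10$ at $x=1,2,3,4$, and $\sum\vartheta(x_a)=0$. If some $|x_a|\ge4$, the other squares add up to at most $12$. The other values of $|\vartheta|$ then add up to at most $4$, a contradiction. So all $|x_a|\le3$.

Let $d_j$ be the number of entries equal to $j$ minus the number equal to $-j$. Then $d_2+4d_3=0$ and $d_1+2d_2+3d_3=0$, so $(d_1,d_2,d_3)=(5,-4,1)d_3$. As there are only seven entries, all $d_j$ vanish. If $k_j$ is the number of entries equal to $j$, we get $k_1+k_2+k_3\le3$ and $k_1+4k_2+9k_3=14$. Hence $k_1=k_2=k_3=1$, and $\lambda$ is a permutation of $\rho$.

\medskip

{\bf Case two: $A=B_4$, $C_4$ or $F_4$.}
These diagrams are chains $1,2,3,4$. For neighboring nodes $a_{ij}=-1$, except that $a_{43}=-2$ in $B_4$, $a_{34}=-2$ in $C_4$, and $a_{32}=-2$ in $F_4$. We take $N=3$ and the following configurations, in which $t=0$ stands for the origin.
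$$
\begin{array}{c|c|c|c|c}
A&\mbox{order}&t&m[t]&g[t]\\ \hline
B_4&4\prec3\prec2\prec1&0&(1,2,3,0)&(0,0,-4,6)\\
&&1&(0,0,1,3)&(0,1,1,-4)\\ \hline
C_4&3\prec2\prec1\prec4&0&(1,2,3,0)&(0,0,-4,3)\\
&&1&(0,0,3,1)&(0,3,-4,1)\\
&&1/4&(1,0,0,1)&(-2,1,2,-2)\\
&&-1/8&(0,1,0,0)&(1,-2,1,0)\\ \hline
F_4&3\prec2\prec1\prec4&0&(1,2,0,1)&(0,-3,5,-2)\\
&&1&(0,1,3,0)&(1,1,-4,3)\\
&&5/2&(0,1,0,0)&(1,-2,2,0)\\
&&-4/5&(0,0,0,1)&(0,0,1,-2)
\end{array}
$$
Condition (B1) can be read off from the table. For (B2) we evaluate \eqref{beta}. In $B_4$,
$$\beta_3[1]=-3+\tfrac32=-\tfrac32,\qquad\beta_4[1]=7-6=1.$$
In $C_4$,
\begin{gather*}
\beta_1[\tfrac14]=1-3+2=0,\qquad\beta_4[\tfrac14]=4-3-1=0,\qquad\beta_2[-\tfrac18]=1-3+1+1=0,\\
\beta_4[1]=4+\tfrac32-8=-\tfrac52,\qquad\beta_3[1]=-3-6+8+\tfrac83=\tfrac53 .
\end{gather*}
In $F_4$,
\begin{gather*}
\beta_2[\tfrac52]=-2-3+5=0,\qquad\beta_4[-\tfrac45]=-1-3+4=0,\\
\beta_2[1]=-2+\tfrac32+4=\tfrac72,\qquad\beta_3[1]=6-6-4+\tfrac53=-\tfrac73 .
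\end{gather*}
In each case $2\beta_i[1]+3\beta_o[1]=0$, where $o$ and $i$ are the nodes carrying the entries $3$ and $1$ of $m[1]$. By Lemma \ref{ring} the three configurations are balanced. Proposition \ref{realize} gives sequences with $h_l^k\to1$ in $C^\infty$ and $\sigma=2M$, where $M=m[0]+3\sum_{t\ne0}m[t]$. We find:
$$
\begin{array}{c|c|c|c}
A&M&(\langle\lambda,\alpha_l^\vee\rangle)_l&\mbox{a coroot orthogonal to }\lambda\\ \hline
B_4&(1,2,6,9)&(1,4,0,-5)&\alpha_3^\vee\\
C_4&(4,5,12,6)&(-2,7,-6,1)&\alpha_1^\vee+\alpha_2^\vee+\alpha_3^\vee+\alpha_4^\vee\\
F_4&(1,8,9,4)&(7,-5,3,2)&\alpha_2^\vee+\alpha_3^\vee+\alpha_4^\vee
\end{array}
$$
Here we use the fact that the sum of the simple coroots over a connected set of nodes is a coroot. No element of $W\rho$ is orthogonal to a coroot, so $\lambda\notin W\rho$.

\medskip

{\bf Case three: the other matrices with $\cox(A)\ge8$.}
For $A_7$, give the nodes $l$ and $8-l$ the masses of the node $l$ in the $B_4$ configuration, and use the order $4,3,5,2,6,1,7$. For $D_5$, with the nodes $4$ and $5$ attached to the node $3$, give both of them the masses of the node $4$ in the $C_4$ configuration, and use the order $3,2,1,4,5$. Condition (B1) still holds. The numbers $g_l[t]$, $\beta_l[t]$ and $\langle\lambda,\alpha_l^\vee\rangle$ are those of the corresponding nodes in Case two. So these configurations are balanced by Lemma \ref{ring}, and $\lambda$ is again orthogonal to a coroot. For $A_7$ we obtain $\sigma=(2,4,12,18,12,4,2)$.

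Every remaining diagram contains one of $A_7$, $B_4$, $C_4$, $D_5$. In particular $E_6$, $E_7$ and $E_8$ contain $D_5$. We give the additional nodes mass zero and put them last in the order. This affects neither the balancing conditions nor the pairings of $\lambda$ with the coroots of the subdiagram. Hence $\lambda\notin W\rho$ in all these cases as well. $\Box$

\begin{thebibliography}{99}

\bibitem{bp} L. Battaglia, A. Pistoia, A unified approach of blow-up phenomena for two-dimensional singular Liouville systems, arXiv:1607.00427.

\bibitem{bou} N. Bourbaki, Lie Groups and Lie Algebras, Chapters 4--6. Springer, Berlin, 2002.

\bibitem{bm} H. Brezis, F. Merle, Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions. {\em Comm. Partial Differential Equations} 16 (1991), 1223--1253.

\bibitem{btd} T. Br\"ocker, T. tom Dieck, Representations of Compact Lie Groups. Graduate Texts in Mathematics 98, Springer, New York, 1985.

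\bibitem{dem} M. del Pino, P. Esposito, M. Musso, Nondegeneracy of entire solutions of a singular Liouville equation. {\em Proc. Amer. Math. Soc.} 140 (2012), 581--588; arXiv:1007.3416.

\bibitem{jlw} J. Jost, C. S. Lin, G. F. Wang, Analytic aspects of the Toda system II: bubbling behavior and existence of solutions. {\em Comm. Pure Appl. Math.} 59 (2006), 526--558.

\bibitem{llwyz} Y. Lee, H. Li, J. Wei, W. Yang, L. Zhang, Degree counting for singular $SU(3)$ Toda systems, arXiv:2611.40595.

\bibitem{lwyz} C. S. Lin, J. Wei, W. Yang, L. Zhang, On rank-2 Toda systems with arbitrary singularities: local mass and new estimates. {\em Anal. PDE} 11 (2018), 873--898.

\bibitem{lwy} C. S. Lin, J. Wei, D. Ye, Classification and nondegeneracy of $SU(n+1)$ Toda system with singular sources. {\em Invent. Math.} 190 (2012), 169--207.

\bibitem{lwz} C. S. Lin, J. Wei, L. Zhang, Classification of blowup limits for $SU(3)$ singular Toda systems. {\em Anal. PDE} 8 (2015), 807--837.

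\bibitem{lyz} C. S. Lin, W. Yang, X. Zhong, A priori estimates of Toda systems, I: the Lie algebras of $A_n$, $B_n$, $C_n$ and $G_2$. {\em J. Differential Geom.} 114 (2020), 337--391.

\bibitem{mv} E. Mukhin, A. Varchenko, Critical points of master functions and flag varieties. {\em Commun. Contemp. Math.} 6 (2004), 111--163.

\bibitem{mpw} M. Musso, A. Pistoia, J. Wei, New blow-up phenomena for $SU(n+1)$ Toda system. {\em J. Differential Equations} 260 (2016), 6232--6266.

\bibitem{nie1} Z. Nie, Blowup masses of Toda systems corresponding to the Weyl groups, arXiv:2503.12360.

\bibitem{nie2} Z. Nie, Analysis of blowup masses in constant-coefficient Toda systems: $W$-invariants and Weyl orbits, arXiv:2610.38905.

\bibitem{wu} L. Wu, Simple blow-up solutions of singular Liouville equations, arXiv:2305.07264.

\bibitem{yang} Y. Yang, Solitons in Field Theory and Nonlinear Analysis. Springer, New York, 2001.

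\end{thebibliography}
\end{document}
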